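\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem*{theo}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\n}{\mathfrak{n}}
\parskip=\medskipamount

\begin{document}
\title{Strictly quarter pinched metrics on rank one symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the complex, quaternionic and octonionic hyperbolic spaces carry
Riemannian metrics of strictly quarter pinched negative curvature which are
bi-Lipschitz equivalent to the symmetric metric. The construction also disproves
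Gromov's conjecture on H\"older homeomorphisms onto the Heisenberg group.
\end{abstract}

\maketitle

\section{Introduction}

Call a Hadamard manifold \emph{$b$-pinched} if its sectional curvature takes values in
$[-b^2,-1]$. Real hyperbolic space is $1$-pinched. The remaining rank one symmetric
spaces of non-compact type, $\C H^m$ and $\mathbb{H}H^m$ $(m\geq 2)$ and
$\mathbb{O}H^2$, are $2$-pinched, or \emph{quarter pinched}.

On these spaces, no metric with sufficiently many symmetries does better. A $b$-pinched
metric with $b<2$ cannot be invariant under a cocompact lattice
\cite{He91,YZ91,MSY93}, nor under a lattice in a horospherical subgroup \cite{BK05}.

In the absence of symmetries, the main tool has been $L^p$-cohomology. Curvature bounds
give rise to nontrivial cocycles with values in $L^p$-spaces, for exponents $p$ which
are governed by these bounds. Hamenst\"adt \cite{H23} constructs such cocycles for all
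non-elementary groups of isometries. Conversely, the $L^p$-cohomology of a space is a
quasi-isometry invariant and therefore restricts the pinching of all metrics in its
quasi-isometry class. In this way Pansu \cite{P08} determined the optimal pinching for
certain homogeneous spaces $\R\ltimes\R^n$. He asked whether quarter pinching is optimal
in the quasi-isometry class of the symmetric spaces listed above. The purpose of this
article is to show that the answer is negative for every one of them.

\begin{theo}
Let $X$ be a rank one symmetric space of non-compact type and of non-constant curvature.
Then for some $b<2$ there is a $b$-pinched Riemannian metric on $X$ which is
bi-Lipschitz equivalent to the symmetric metric. All covariant derivatives of its
curvature tensor are bounded.
\end{theo}

Thus neither $L^p$-cohomology nor any other quasi-isometry invariant separates these
spaces from the strictly quarter pinched Hadamard manifolds. We do not determine the
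best value of $b$, and the value given by the proof is close to $2$. For $\C H^2$ the
infimum lies in $[3/2,2)$, see Remark \ref{lp}.

The pinching problem has a counterpart on the ideal boundary. If $N$ is a two-step
nilpotent group with Carnot--Carath\'eodory distance $d_{cc}$, then any smooth chart
$\R^n\to (N,d_{cc})$ is locally H\"older continuous with exponent $1/2$. Gromov
\cite{G96} conjectured that for the Heisenberg groups no homeomorphism has a larger
exponent, and in dimension three he proved the upper bound $2/3$. The closest earlier
result known to us is due to Wenger and Young \cite{WY18}. For the three-dimensional
Heisenberg group they construct proper maps of degree one with any exponent below $2/3$,
but their construction does not give injectivity. The proof of the Theorem yields

\begin{cor}
Let $N$ be a non-abelian simply connected two-step nilpotent Lie group of dimension $n$
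which contains a lattice, for example a Heisenberg group. Then for some $\alpha>1/2$
there is a locally $\alpha$-H\"older homeomorphism $\R^n\to (N,d_{cc})$.
\end{cor}

Both results are obtained from an expanding map of a nilmanifold $\Gamma\backslash N$.
The standard dilation stretches horizontal vectors by a factor $L$ and central vectors
by $L^2$, and this is the origin of the numbers $2$ and $1/2$. We first apply a
diffeomorphism which winds the central circles into almost horizontal curves, and then
we dilate. This lowers the largest expansion rate. The difficulty is to do so while
losing much less in the smallest expansion rate. We achieve this by convex integration
in the spirit of Nash \cite{N54}, with a recursion modelled on Aleksandrov's
construction of inner functions \cite{A82}. The passage from an expanding map to a
homeomorphism is due to Shub \cite{S69}, and the device of stretching horospheres to
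control curvature goes back to Heintze \cite{H74}.

The article is organized as follows. In Section \ref{diffeo} we formulate a condition
on a diffeomorphism of a nilmanifold which leads to an expanding map with pinched
expansion rates. In Section \ref{circle} we construct diffeomorphisms which make one
family of central circles almost horizontal on average. Section \ref{average} turns this
into a pointwise statement and verifies the condition. The Theorem and the Corollary are
proved in Section \ref{pinched}. The appendix contains the curvature computation which
is used there.

\section{Diffeomorphisms of nilmanifolds}\label{diffeo}

Throughout, $\n=V\oplus Z$ is a two-step nilpotent Lie algebra with $Z=[\n,\n]\neq 0$.
We assume that $\n$ is \emph{rational}, that is, the structure constants are rational
for suitable bases of $V$ and $Z$. By Malcev's criterion, this holds for a suitable
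complement $V$ of $Z$ whenever the corresponding group has a lattice. The group is
$N=V\times Z$, with product
\[(x,z)(x',z')=(x+x',\,z+z'+\tfrac12[x,x']).\]
Let $\Pi:N\to V$ be the projection, and let $\delta_t(x,z)=(tx,t^2z)$ be the dilations.

\begin{example}\label{iwasawa}
For $\mathbb{K}=\C,\mathbb{H},\mathbb{O}$, the horospherical subgroup of the isometry
group of $\mathbb{K}H^m$ is given by $V=\mathbb{K}^{m-1}$, $Z={\rm Im}\,\mathbb{K}$ and
$[x,y]={\rm Im}\sum_i\bar x_iy_i$. Its structure constants in the standard bases are
integers.
\end{example}

Among the brackets of the basis vectors of $V$ choose a basis $\zeta_1,\dots,\zeta_c$
of $Z$, and let $Z_\Z$ be the lattice it spans. A suitable integer multiple of the basis
of $V$ spans a lattice $V_\Z$ with $[V_\Z,V_\Z]\subset 2Z_\Z$. Then
$\Gamma=V_\Z\times Z_\Z$ is a cocompact lattice in $N$, and
$\delta_k\Gamma\subset\Gamma$ for all integers $k\geq1$. Put $M=\Gamma\backslash N$.
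Integrals over $M$ are taken with respect to the Haar probability measure. We also fix
an inner product on $\n$ for which $V\perp Z$ and the $\zeta_j$ are orthonormal.

For $y\in\n$ let $X_y$ be the corresponding left invariant vector field. For a vector
valued function $F$ on $N$ and a subspace $U\subset\n$, we denote by $\nabla_UF$ the
field of linear maps $y\in U\mapsto X_yF$. We trivialize $TN$ by left translations. The
differential of a map $N\to N$ is then a field of endomorphisms of $V\oplus Z$, which we
write as a $2\times2$ block matrix. For instance, $D\delta_t={\rm diag}(t,t^2)$.

\begin{definition}
Let $\D$ be the group of diffeomorphisms of $N$ which commute with the left translations
by $\Gamma$ and are smoothly isotopic to the identity through such diffeomorphisms.
For $g\in\D$ let $C_g$ be the block $Z\to Z$ of $Dg$, and let
\[B_g=\nabla_V(\Pi\circ g^{-1})\]
be the block $V\to V$ of the differential of the \emph{inverse} of $g$.
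\end{definition}

The differentials of $g$ and $g^{-1}$ are $\Gamma$-invariant and hence bounded. For a
field of linear maps, $\Vert\cdot\Vert$ denotes the supremum of the operator norm over
$N$. We shall look for a map $g\in\D$ with the following property.

{\bf Condition $(*)$:} There are numbers $\beta\geq1$ and $\gamma>0$ with
\[\Vert B_g\Vert<\beta,\qquad \Vert C_g\Vert<\gamma,\qquad \beta^2\gamma<1.\]

\begin{proposition}\label{expanding}
Let $g\in\D$ satisfy $(*)$. Then there are an integer $L\geq2$, numbers
$1<\lambda\leq\Lambda$ with $\Lambda<\lambda^2\leq L^2$, and a left invariant Riemannian
metric $m_0$ on $N$ with $V\perp Z$, such that $f=\delta_L\circ g$ satisfies
\begin{equation}\label{rates}
\lambda^2m_0\leq f^*m_0\leq\Lambda^2m_0.
\end{equation}
\end{proposition}
\begin{proof}
Define $m_0$ by $m_0(y+z,y+z)=L|y|^2+|z|^2$ for $y\in V$, $z\in Z$. Passing to an
$m_0$-orthonormal frame multiplies the block $Z\to V$ of a matrix by $L^{1/2}$ and the
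block $V\to Z$ by $L^{-1/2}$. As $Df=D\delta_L\cdot Dg$ and
$Df^{-1}=Dg^{-1}\cdot D\delta_L^{-1}$, in this frame we have
\[Df=\begin{pmatrix}O(L)&O(L^{3/2})\\ O(L^{3/2})&L^2C_g\end{pmatrix},\qquad
Df^{-1}=\begin{pmatrix}L^{-1}B_g&O(L^{-3/2})\\ O(L^{-3/2})&O(L^{-2})\end{pmatrix},\]
with constants only depending on $g$. Thus for large $L$, the estimate (\ref{rates})
holds with $\lambda=L/\beta>1$ and $\Lambda=\gamma L^2$. The inequality
$\Lambda<\lambda^2$ is the same as $\beta^2\gamma<1$.
\end{proof}

The blocks $B_g$ and $C_g$ are almost multiplicative under composition if the second map
oscillates much faster than the first. For $g\in\D$ and an integer $k\geq1$ put
\[g^{(k)}=\delta_k^{-1}\circ g\circ\delta_k.\]
Since $\delta_k\Gamma\subset\Gamma$, this is again an element of $\D$.

\begin{lemma}\label{compose}
For $g,g'\in\D$ the map $h=g^{(k)}\circ g'$ satisfies
\[C_h(q)=C_g(\delta_kg'(q))\,C_{g'}(q)+O(1/k),\qquad
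\Vert B_h\Vert\leq\Vert B_g\Vert\,\Vert B_{g'}\Vert+O(1/k),\]
with constants only depending on $g$ and $g'$.
\end{lemma}
\begin{proof}
Conjugation by $D\delta_k$ has the effect
\[\begin{pmatrix}a_{11}&a_{12}\\ a_{21}&a_{22}\end{pmatrix}\longmapsto
\begin{pmatrix}a_{11}&ka_{12}\\ k^{-1}a_{21}&a_{22}\end{pmatrix}.\]
The lower right block of $Dh=Dg^{(k)}\cdot Dg'$ only involves the lower row of the first
factor. The upper left block of $Dh^{-1}=D(g')^{-1}\cdot D(g^{-1})^{(k)}$ only involves
the left column of the second factor. In both cases the large entry $ka_{12}$ does not
occur, and the lemma follows.
\end{proof}

\section{Almost horizontal circle fibrations}\label{circle}

In this section we fix one basis vector $\zeta=\zeta_j$ of $Z$, and we let $Z'$ be the
span of the other ones. For $t>0$ let $\Delta(t)$ be the endomorphism of $Z$ which
multiplies $\zeta$ by $t$ and is the identity on $Z'$. We call a function on $N$
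\emph{admissible} if it is smooth and invariant under the left translations by $\Gamma$
and by $Z'$. Equivalently, it is a smooth function on the circle bundle
\[\Gamma Z'\backslash N\to V/V_\Z,\]
whose fibers are the curves $t\mapsto q\exp(t\zeta)$, $t\in[0,1]$. If $F$ is admissible,
then so is $F\circ\delta_k$ for every integer $k\geq1$.

By the choice of the basis of $Z$, there are $u,v\in V$ with $[u,v]=\zeta$. We identify
the plane $P$ spanned by $u,v$ with $\C$ via $su+tv\mapsto s+it$. Our building block is
a theta function which is antiholomorphic along $P$.

\begin{lemma}\label{theta}
There are admissible functions $w,E:N\to\C$ such that
\begin{enumerate}
\item $X_\sigma w=E\bar\sigma$ for all $\sigma\in P=\C$;
\item $|E|\leq 1/10$ and $\int_M|E|^2>0$;
\item the distribution of $E$ on $M$ is invariant under the rotations of $\C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r$ be the linear form on $Z$ with $r(\zeta)=1$ and $r(Z')=0$. The two-form
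$r([\cdot,\cdot])$ on $V$ is nondegenerate on $P$. Let $V'$ be the orthogonal complement
of $P$ for this form, and write $x\in V$ as $x=su+tv+x'$ with $x'\in V'$. On functions
of $(s,t,x',r)$ we have
\[X_u=\partial_s-\tfrac t2\partial_r,\qquad X_v=\partial_t+\tfrac s2\partial_r.\]
For an integer $\ell\geq1$ put
\[w_0=\exp\bigl(2\pi i\ell r-\tfrac{\pi\ell}{2}(s^2+t^2+|x'|^2)\bigr).\]
Then $X_uw_0=-\pi\ell(s+it)w_0$ and $X_vw_0=-iX_uw_0$. As $w_0$ is invariant under
$Z_\Z$ and $Z'$, the series
\[w(q)=\sum_{x\in V_\Z}w_0((x,0)q),\]
which converges locally uniformly with all derivatives, defines an admissible function.
By left invariance, it satisfies $X_vw=-iX_uw$. This is (1) for $E=X_uw$.

At the identity of $N$ the series tends to $1$ as $\ell\to\infty$, so we can fix $\ell$
with $w\not\equiv0$. If $E$ vanished identically, then so would
$[X_u,X_v]w=X_\zeta w=2\pi i\ell w$. Hence (2) holds after multiplying $w$ by a small
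constant. Finally, (3) follows from $E(q\exp(t\zeta))=e^{2\pi i\ell t}E(q)$.
\end{proof}

We shall also use that for every continuous function $F$ on $M\times M$,
\begin{equation}\label{mixing}
\lim_{k\to\infty}\int_MF(q,\delta_kq)\,dq=\int_M\int_MF(q,q')\,dq'\,dq.
\end{equation}
Indeed, let $\mathcal{F}$ be a bounded fundamental domain for $\Gamma$. The sets
$\delta_k^{-1}(\gamma\mathcal{F})$, $\gamma\in\delta_k\Gamma\backslash\Gamma$, project to
a partition of $M$ into pieces of diameter $O(1/k)$, and $\delta_k$ maps each piece
bijectively onto $M$ with constant Jacobian.

The following is the main step of the construction. Its point is that the determinant
decays exponentially in $n$, while the derivative only grows linearly.

\begin{proposition}\label{inner}
There are numbers $c_0>0$ and $\theta\in(0,1)$ such that for every $n\geq1$ there is an
admissible function $W:N\to P$ with the following properties.
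\begin{enumerate}
\item $\Vert\nabla_VW\Vert\leq c_0n$.
\item At every point, $\nabla_PW$ has norm less than one as a real linear map of $\C$.
\item $\int_M\det(1+\nabla_PW)\leq2\theta^n$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\kappa=\int_M|E|^2$ and $\theta=1-\kappa/10$. Let $\mu\in\C$ with
$\rho=1-|\mu|^2>0$. Then
\begin{equation}\label{step}
1-|\mu+\rho E|^2=\rho\,(1+y),\qquad\text{where }
y=-2\,{\rm Re}(\bar\mu E)-\rho|E|^2,
\end{equation}
and $|y|\leq1/4$ by Lemma \ref{theta}(2). By Lemma \ref{theta}(3), the functions
${\rm Re}(\bar\mu E)$ and ${\rm Re}(\bar\mu E)|E|^2$ have mean zero, and
${\rm Re}(\bar\mu E)^2$ has mean $|\mu|^2\kappa/2$. Thus $\int_My=-\rho\kappa$ and
$\int_My^2\geq2|\mu|^2\kappa$. As $\sqrt{1+y}\leq1+y/2-y^2/16$ for $|y|\leq1/4$, we
obtain
\begin{equation}\label{gain}
\int_M\sqrt{1+y}\leq1-\tfrac12\rho\kappa-\tfrac18|\mu|^2\kappa\leq1-\kappa/8<\theta.
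\end{equation}

Fix $n$ and a number $\epsilon>0$ with $\epsilon<\frac12(3/4)^n$ and
$5\epsilon\leq\theta^n$. Starting from $\mu_0=W_0=0$, define admissible functions by
\[\rho_i=1-|\mu_i|^2,\qquad
\mu_{i+1}=\mu_i+\rho_i\,(E\circ\delta_{k_i}),\qquad
W_{i+1}=W_i+k_i^{-1}\rho_i\,(w\circ\delta_{k_i}),\]
where the integers $k_0,\dots,k_{n-1}$ are chosen one after the other as follows.

By (\ref{step}), we have $\rho_i\geq(3/4)^i$ for any choice. By (\ref{mixing}),
(\ref{step}) and (\ref{gain}), for all sufficiently large $k_i$ we have
\[\int_M\sqrt{\rho_{i+1}}\leq\theta\int_M\sqrt{\rho_i}.\]
Furthermore,
\[\nabla_VW_{i+1}=\nabla_VW_i+\rho_i\,(\nabla_Vw)\circ\delta_{k_i}
+k_i^{-1}(w\circ\delta_{k_i})\nabla_V\rho_i.\]
Since $\rho_i$ does not depend on $k_i$, we may also require that the last term has norm
at most $\epsilon/n$, and that the same holds for its restriction to $P$ with respect to
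the norm of $\C$.

Put $W=W_n$. Then $\Vert\nabla_VW\Vert\leq n\Vert\nabla_Vw\Vert+1$, which gives (1). By
Lemma \ref{theta}(1), the map $\nabla_PW$ is within distance $\epsilon$ of the map
$\sigma\mapsto\mu_n\bar\sigma$. As $1-|\mu_n|\geq\rho_n/2>\epsilon$, this gives (2). The
map $\sigma\mapsto\sigma+\mu_n\bar\sigma$ has determinant $\rho_n$ and norm at most $2$.
Therefore
\[\int_M\det(1+\nabla_PW)\leq\int_M\rho_n+5\epsilon
\leq\int_M\sqrt{\rho_n}+\theta^n\leq2\theta^n.\qedhere\]
\end{proof}

We now move the fibers of $\Pi$ to the fibers of $\Pi+W$.

\begin{proposition}\label{fibration}
For every $n\geq1$ there are $g\in\D$ and a positive admissible function $\tau$ with
\[\Vert B_g\Vert\leq1+c_0n,\qquad C_g=\Delta(\tau),\qquad\int_M\tau\leq2\theta^n.\]
\end{proposition}
\begin{proof}
Let $W$ be as in Proposition \ref{inner}. By property (2), for $t\in[0,1]$ the
endomorphism $1+t\nabla_PW$ of $P$ is invertible, with positive determinant. Let $Y_t$
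be the vector field on $N$ which is given in the left invariant trivialization by
\[Y_t=-(1+t\nabla_PW)^{-1}W\in P.\]
It is invariant under $\Gamma$ and $Z'$. As $M$ is compact, it generates an isotopy
$g_t$ starting at the identity, and $g_t$ commutes with $\Gamma$ and $Z'$. Put
$g=g_1\in\D$. We have
\[\frac{d}{dt}(\Pi+tW)(g_t(q))=\bigl(W+(1+t\nabla_PW)Y_t\bigr)(g_t(q))=0.\]
Hence $\Pi\circ g^{-1}=\Pi+W$ and $B_g=1+\nabla_VW$, which gives the first claim.

As $[P,P]=\R\zeta$, the subspace $P\oplus\R\zeta$ is the Lie algebra of a subgroup $H$.
The fields $Y_t$ are tangent to the cosets $qH$, so $g$ preserves each of these cosets,
and $Dg$ maps $\zeta$ into $P\oplus\R\zeta$. Since $g$ commutes with $Z'$, its
differential is the identity on $Z'$. Thus $C_g$ is the identity on $Z'$, and
$C_g\zeta=\tau\zeta$ for an admissible function $\tau$.

For an invertible block matrix $A$, Jacobi's identity states that
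$\det A_{22}=\det A\cdot\det (A^{-1})_{11}$. Since $W$ takes values in $P$, it yields
\[\tau(q)=\det Dg(q)\cdot\det B_g(g(q))=\det Dg(q)\cdot\det(1+\nabla_PW)(g(q)).\]
This is positive. As $\det Dg$ is the Jacobian of $g$ for the Haar measure, a change of
variables shows that $\int_M\tau=\int_M\det(1+\nabla_PW)\leq2\theta^n$.
\end{proof}

\section{Averaging over the base torus}\label{average}

We keep the notation of Section \ref{circle}. The function $\tau$ in Proposition
\ref{fibration} is only small on average. In this section we replace it by its mean
value, at almost no cost in $B_g$. For an admissible function $\tau$ put
\[\bar\tau(q)=\int_0^1\tau(q\exp(t\zeta))\,dt.\]
This function only depends on the image of $q$ in the torus $V/V_\Z$. The first lemma
averages along the circles by reparameterizing them.

\begin{lemma}\label{repar}
Let $g\in\D$ and let $\tau$ be a positive admissible function. Then there is $R\in\D$
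with $\Pi\circ R=\Pi$ such that $h=g\circ R^{-1}$ satisfies
\[B_h=B_g,\qquad C_h(R(q))=C_g(q)\,\Delta(\bar\tau(q)/\tau(q)).\]
\end{lemma}
\begin{proof}
The function $F=\tau/\bar\tau-1$ has mean zero on each circle. Hence the admissible
function $s(q)=\int_0^1tF(q\exp(t\zeta))\,dt$ solves $X_\zeta s=F$. For
$\epsilon\in[0,1]$, the map $R_\epsilon(q)=q\exp(\epsilon s(q)\zeta)$ restricts to a
diffeomorphism of each line $q\exp(\R\zeta)$, because $1+\epsilon F>0$ and $s$ is
bounded. Thus $R=R_1$ belongs to $\D$, and $\Pi\circ R=\Pi$. The differential of $R$
preserves $Z$ and acts on it as $\Delta(\tau/\bar\tau)$. The formula for $C_h$ now
follows from $h\circ R=g$, and the one for $B_h$ from
$\Pi\circ h^{-1}=\Pi\circ g^{-1}$.
\end{proof}

To average over the torus as well, we bend the circles slightly, so that on a small
scale their projections to the torus become equidistributed.

\begin{lemma}\label{bend}
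There is an admissible function $a:N\to V$ with the following property. For every
continuous function $\varphi$ on $V/V_\Z$,
\[\int_0^1\varphi\bigl(x+\nu\,a(q\exp(t\zeta))\bigr)\,dt\to\int_{V/V_\Z}\varphi
\qquad(\nu\to\infty),\]
uniformly in $x\in V$ and $q\in N$.
\end{lemma}
\begin{proof}
Let $(\chi_l)$ be a finite smooth partition of unity on $V/V_\Z$ such that the circle
bundle is trivial near the support of each $\chi_l$. Let $t_l\in\R/\Z$ be a fiber
coordinate there, with $X_\zeta t_l=1$. Choose a basis $(e_i)$ of $V$ and pairwise
distinct positive integers $n_{il}$, and put
\[a=\sum_{i,l}\chi_l\cos(2\pi n_{il}t_l)\,e_i.\]
For every linear form $\xi\neq0$ on $V$ and every $q$, the function
$\phi_q(t)=\xi(a(q\exp(t\zeta)))$ is a non-constant trigonometric polynomial. In
particular, $\phi_q'$ has only finitely many zeros in $[0,1]$.

By uniform approximation we may assume that $\varphi$ is a nontrivial character. We then
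have to show that $\int_0^1e^{i\nu\phi_q(t)}dt\to0$ uniformly in $q$, for a fixed
$\xi\neq0$. Let $\psi:\R\to[0,1]$ be a smooth even function of compact support which
equals $1$ near $0$ and is non-increasing on $[0,\infty)$. As $\sigma\searrow0$, the
continuous functions $q\mapsto\int_0^1\psi(\phi_q'(t)/\sigma)\,dt$ on $M$ decrease to
zero, and by Dini's theorem they do so uniformly. For fixed $\sigma$, integration by
parts shows that
\[\int_0^1e^{i\nu\phi_q(t)}\bigl(1-\psi(\phi_q'(t)/\sigma)\bigr)\,dt=O(1/\nu)\]
uniformly in $q$. Together these two facts prove the lemma.
\end{proof}

\begin{proposition}\label{uniform}
Let $g\in\D$ with $C_g=\Delta(\tau)$ for a positive admissible function $\tau$, and put
$\eta=\int_M\tau$. Then for every $\epsilon_0>0$ there is $h\in\D$ with
\[\Vert B_h\Vert\leq\Vert B_g\Vert+\epsilon_0,\qquad
\Vert C_h-\Delta(\eta)\Vert\leq\epsilon_0.\]
\end{proposition}
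\begin{proof}
By Lemma \ref{repar}, we may replace $\tau$ by $\bar\tau$. So assume that
$\tau=\varphi\circ\Pi$ for a positive function $\varphi$ on $V/V_\Z$ with mean $\eta$.

Let $a$ be as in Lemma \ref{bend}, and put $g_\epsilon(q)=q\exp(\epsilon a(q))$. As
$\epsilon\to0$, the induced maps of $M$ converge to the identity in the $C^1$-topology.
Thus $g_\epsilon\in\D$ for small $\epsilon>0$, and $B_{g_\epsilon}$ and $C_{g_\epsilon}$
converge uniformly to the identity. We have $\Pi\circ g_\epsilon=\Pi+\epsilon a$. Hence
by Lemma \ref{compose}, the map $g'=g^{(k)}\circ g_\epsilon$ satisfies
\[C_{g'}=\Delta(\tau_k)\,C_{g_\epsilon}+O(1/k),\qquad\text{where }
\tau_k=\varphi(k\Pi+k\epsilon a).\]
The function $\tau_k$ is admissible. By Lemma \ref{bend}, for fixed $\epsilon$ we have
$\bar\tau_k\to\eta$ uniformly as $k\to\infty$.

Apply Lemma \ref{repar} to $g'$ and $\tau_k$. The resulting maps $R$ and $h$ satisfy
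\begin{align*}
\Vert B_h\Vert&\leq\Vert B_g\Vert\,\Vert B_{g_\epsilon}\Vert+O(1/k),\\
C_h\circ R&=\Delta(\bar\tau_k)+
\Delta(\tau_k)\,(C_{g_\epsilon}-1)\,\Delta(\bar\tau_k/\tau_k)+O(1/k).
\end{align*}
Here we used that $\tau_k$ and $\bar\tau_k$ take values in the interval
$[\min\varphi,\max\varphi]\subset(0,\infty)$, which depends neither on $k$ nor on
$\epsilon$. It now suffices to choose first $\epsilon$ small and then $k$ large.
\end{proof}

\begin{theorem}\label{star}
For every rational two-step nilpotent Lie algebra $\n$ there is a map $g\in\D$ which
satisfies Condition $(*)$.
\end{theorem}
\begin{proof}
Apply Propositions \ref{fibration} and \ref{uniform} to each of the vectors
$\zeta_1,\dots,\zeta_c$, and write $\Delta_j$ for the corresponding diagonal matrices.
We obtain constants $c_1\geq1$ and $\theta\in(0,1)$ with the following property. For
every $n\geq1$ there are numbers $0<\eta_j\leq2\theta^n$ and maps $h_j\in\D$
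$(j=1,\dots,c)$ with $\Vert B_{h_j}\Vert\leq c_1n$ and with $C_{h_j}$ as close to the
constant matrix $\Delta_j(\eta_j)$ as we wish. Put
\[g=h_c^{(k_c)}\circ\dots\circ h_2^{(k_2)}\circ h_1,\]
where each $k_j$ is large in comparison with the preceding choices. By Lemma
\ref{compose}, we can arrange that $\Vert B_g\Vert<2(c_1n)^c$, and that $C_g$ is
uniformly so close to
\[\Delta_c(\eta_c)\cdots\Delta_1(\eta_1)={\rm diag}(\eta_1,\dots,\eta_c)\]
that $\Vert C_g\Vert<3\theta^n$. For large $n$ we have $12(c_1n)^{2c}\theta^n<1$, and
then $g$ satisfies $(*)$.
\end{proof}

\section{Pinched metrics on Hadamard manifolds}\label{pinched}

Let $X_N$ be the manifold $\R\times N$ with the homogeneous, and hence complete, metric
\[dt^2+\delta_{e^t}^*m,\]
where $m$ is a left invariant metric on $N$. The bi-Lipschitz class of this metric does
not depend on $m$. If $N$ is as in Example \ref{iwasawa}, then for a suitable $m$ this
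is the symmetric space $\mathbb{K}H^m$ in horospherical coordinates, see \cite{H74}.
Thus the Theorem from the introduction is a special case of

\begin{theorem}\label{general}
Let $\n$ be a rational two-step nilpotent Lie algebra. Then for some $b<2$ there is a
$b$-pinched Riemannian metric on $X_N$ which is bi-Lipschitz equivalent to the
homogeneous metric, and all covariant derivatives of its curvature tensor are bounded.
\end{theorem}
\begin{proof}
Let $f=\delta_L\circ g$ and $m_0,\lambda,\Lambda$ be given by Theorem \ref{star} and
Proposition \ref{expanding}. Then $b_0=\log\Lambda/\log\lambda$ lies in $[1,2)$. Choose
$b_1\in(b_0,2)$ and $\epsilon\in(0,1/2)$ with
\begin{equation}\label{choice}
b_1^2+2\epsilon<4(1-2\epsilon).
\end{equation}
Choose also a smooth non-decreasing function $\chi:[0,1]\to[0,1]$ which equals $0$ near
$0$ and $1$ near $1$, and which satisfies $(b_0-1)\chi'\leq b_1-1$.

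For $i\geq1$ we have $f^i=\delta_{L^i}\circ g^{(L^{i-1})}\circ\dots\circ g^{(L)}\circ g$.
This map has the same form as $f$, and it satisfies (\ref{rates}) with the constants
$\lambda^i,\Lambda^i$. Passing to $f^i$ therefore does not change $b_0$, and we may
assume that $T=\log\lambda$ is so large that $\max|\chi''|\leq\epsilon T$.

\emph{The metric.} As $f(\gamma q)=\delta_L(\gamma)f(q)$ for $\gamma\in\Gamma$, the
metric $f^*m_0$ is $\Gamma$-invariant. By (\ref{rates}) we can write
\[f^*m_0=m_0(e^{2T(1+K)}\,\cdot\,,\cdot)\]
for a smooth $\Gamma$-invariant field $K$ of $m_0$-symmetric endomorphisms with
eigenvalues in $[0,b_0-1]$. For $t\in[0,T]$ put
\[m_t=m_0(e^{2t+2T\chi(t/T)K}\,\cdot\,,\cdot).\]
Then $m_t=e^{2t}m_0$ near $t=0$, and $m_t=e^{2(t-T)}f^*m_0$ near $t=T$. Hence the rule
$m_{t+T}=f^*m_t$ extends $m_t$ to a smooth family of metrics on $N$, defined for all
$t\in\R$. For $\nu>0$ let $Y$ be the manifold $\R\times N$ with the metric
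$dt^2+\nu^2m_t$. The map
\[\sigma_f(t,q)=(t-T,f(q))\]
is an isometry of $Y$. The translates of the slab $[0,T]\times N$ under the powers of
$\sigma_f$ cover $Y$, and $\Gamma$ acts isometrically and cocompactly on this slab. In
particular, all covariant derivatives of the curvature tensor of $Y$ are bounded.

\emph{The curvature.} For $t\in[0,T]$ we have $\dot m_t=2m_t(S_t\,\cdot\,,\cdot)$, where
\[S_t=1+\chi'(t/T)K,\qquad\dot S_t=T^{-1}\chi''(t/T)K.\]
The endomorphism $K$ is symmetric for each $m_t$. Thus the eigenvalues of $S_t$ lie in
$[1,b_1]$, and the $m_t$-norm of $\dot S_t$ is at most $\epsilon$. By Proposition
\ref{curvature}, applied to $[0,T]\times M$, we can fix $\nu$ so that the curvature of
$Y$ takes values in $[-b_1^2-2\epsilon,-1+2\epsilon]$. By (\ref{choice}), a constant
multiple of the metric of $Y$ then has curvature in $[-b^2,-1]$ for some $b<2$.

\emph{Comparison with $X_N$.} The map $\sigma(t,q)=(t-\log L,\delta_Lq)$ is an isometry
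of $X_N$. As $g\in\D$, there is a smooth isotopy $g_t$, $t\in[0,T]$, which commutes with
$\Gamma$, equals the identity near $t=0$, and equals $g$ near $t=T$. Put
\[\Phi(t,q)=(t\log L/T,\ g_t(q))\qquad(0\leq t\leq T).\]
For $t$ near $T$ we have $\sigma\Phi(t,q)=((t-T)\log L/T,f(q))$. Hence the rule
$\Phi\circ\sigma_f=\sigma\circ\Phi$ extends $\Phi$ to a diffeomorphism $Y\to X_N$. On
the slab $[0,T]\times N$ the map $\Phi$ commutes with $\Gamma$, so its differential and
the inverse of its differential are bounded there. As $\sigma_f$ and $\sigma$ are
isometries, the same bounds hold everywhere. Thus $\Phi$ is bi-Lipschitz. In particular
$Y$ is complete, and since it is simply connected, it is a Hadamard manifold. The
push-forward under $\Phi$ of the rescaled metric of $Y$ has all the required properties.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $f=\delta_L\circ g$ be as in Proposition \ref{expanding}, and let $d$ be the
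distance of $m_0$. Both $\delta_L^{-1}$ and $f^{-1}$ are strict contractions for $d$,
and $d(f(q),\delta_L(q))$ is $\Gamma$-invariant and hence bounded.

We first repeat the argument of \cite{S69}. Let $\mathcal{M}$ be the space of continuous
maps $N\to N$ at bounded distance from the identity. It is complete for the supremum
distance. For $f_1,f_2\in\{f,\delta_L\}$, the map
$\phi\mapsto f_1^{-1}\circ\phi\circ f_2$ is a strict contraction of $\mathcal{M}$. Hence
there are $h,h'\in\mathcal{M}$ with $h\circ f=\delta_L\circ h$ and
$h'\circ\delta_L=f\circ h'$. By uniqueness of the fixed point for $f_1=f_2$, both
$h\circ h'$ and $h'\circ h$ are the identity. So $h$ is a homeomorphism.

Let $0<d(q,q')\leq1$, and choose $i\geq0$ with
$\Lambda^{-i-1}<d(q,q')\leq\Lambda^{-i}$. Then $d(f^iq,f^iq')\leq1$. Since
$h\in\mathcal{M}$, the points $\delta_L^ih(q)=h(f^iq)$ and $\delta_L^ih(q')=h(f^iq')$
are at uniformly bounded distance for $d$. By left invariance and compactness of balls,
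their Carnot--Carath\'eodory distance is at most a constant $c_2$. As $\delta_L$
multiplies $d_{cc}$ by $L$, we conclude that
\[d_{cc}(h(q),h(q'))\leq c_2L^{-i}\leq c_2L\,d(q,q')^\alpha,\qquad
\alpha=\frac{\log L}{\log\Lambda}.\]
Since $\Lambda<L^2$, we have $\alpha>1/2$. Finally, $d$ is locally bi-Lipschitz
equivalent to the Euclidean distance on $N=V\times Z=\R^n$.
\end{proof}

\begin{remark}
The metric of $Y$ is $\Gamma$-invariant on $[0,\infty)\times N$. On the slab
$[-iT,-(i-1)T]\times N$ the construction only provides invariance under the subgroup
$\delta_L^i\Gamma$, and these subgroups have trivial intersection. By \cite{BK05}, such
a loss of symmetry cannot be avoided.
\end{remark}

\begin{remark}\label{lp}
Lower bounds for $b$ come from $L^p$-cohomology. By \cite{P08}, the $L^p$-cohomology in
degree two of a $b$-pinched Hadamard manifold of dimension four vanishes for
$1<p<1+1/(2b)$. For $\C H^2$ it does not vanish for $4/3<p<4$. So $b\geq3/2$ for every
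metric on $\C H^2$ as in the Theorem. We do not know whether this bound is sharp, nor
whether exponents close to $2/3$ occur in the Corollary for the three-dimensional
Heisenberg group.
\end{remark}

\appendix
\section{Curvature of stretched metrics}

In this appendix $M$ is any closed manifold of dimension at least two, and $m_t$,
$t\in[0,T]$, is a smooth family of Riemannian metrics on $M$. Define the $m_t$-symmetric
endomorphism field $S_t$ by $\dot m_t=2m_t(S_t\,\cdot\,,\cdot)$.

\begin{proposition}\label{curvature}
Assume that the eigenvalues of $S_t$ lie in $[1,b]$ and that the $m_t$-norm of
$\dot S_t$ is at most $\epsilon>0$. Then for all sufficiently large $\nu$, the sectional
curvature of the metric $dt^2+\nu^2m_t$ on $[0,T]\times M$ takes values in
$[-b^2-2\epsilon,-1+2\epsilon]$.
\end{proposition}
\begin{proof}
The shape operator of the slice $\{t\}\times M$ is $S=S_t$, and the Levi Civita
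connection $\nabla$ of the slice is that of $m_t$. Neither depends on $\nu$. Let $v,w$
be tangent to the slice and orthonormal for $\langle\,,\rangle=\nu^2m_t$. The Riccati,
Gauss and Codazzi equations read
\begin{align*}
\sec(\partial_t,w)&=-\langle(\dot S+S^2)w,w\rangle,\\
\sec(v,w)&=\nu^{-2}\sec_{m_t}(v,w)
-\bigl(\langle Sv,v\rangle\langle Sw,w\rangle-\langle Sv,w\rangle^2\bigr),\\
|\langle R(v,w)w,\partial_t\rangle|&=|\langle(\nabla_vS)w-(\nabla_wS)v,w\rangle|.
\end{align*}
The first quantity lies in $[-b^2-\epsilon,-1+\epsilon]$. In the second line, the
expression in parentheses is the determinant of the restriction of
$\langle S\,\cdot\,,\cdot\rangle$ to the plane spanned by $v,w$, so it lies in
$[1,b^2]$. The vectors $v,w$ have $m_t$-length $\nu^{-1}$, so the third quantity is
$O(\nu^{-1})$. By compactness, this bound and the bound for $\sec_{m_t}$ are uniform.

Every tangent plane has an orthonormal basis of the form $w$,
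$\cos\vartheta\,\partial_t+\sin\vartheta\,v$, with $v,w$ as above. Its curvature equals
\[\cos^2\vartheta\,\sec(\partial_t,w)+\sin^2\vartheta\,\sec(v,w)
+2\sin\vartheta\cos\vartheta\,\langle R(v,w)w,\partial_t\rangle.\]
This is within $O(\nu^{-1})$ of the interval $[-b^2-\epsilon,-1+\epsilon]$, and the
proposition follows.
\end{proof}

\end{document}
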